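\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cs}{\operatorname{cs}}
\newcommand{\Nin}{\mathcal N_{\mathrm{in}}}
\newcommand{\Nsp}{\mathcal N_{\mathrm{sp}}}
\newcommand{\dd}{\,\mathrm d}

\title{On the number of nodal domains of Hecke--Maass cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\varphi$ be a Hecke--Maass cusp form on the modular surface, with eigenvalue $\frac14+t^2$. We show that $\varphi$ has at least $t^{1+c}$ nodal domains, where $c>0$ is absolute. If $\varphi$ is even, we also show that the number of nodal domains preserved by the reflection of the surface is $\Theta(t\log t)$. This closes the gap between the bounds $t$ and $t\log t$ of Ghosh, Reznikov and Sarnak. Both results are unconditional and hold for every form with $t$ large. The proof combines the Kac--Rice formula with a Gaussian approximation valid in a growing belt of the cusp.

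\medskip\noindent\textbf{AMS classification.} 11F12, 58J50, 60G15, 60F05.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Setup and main result}

Let $\varphi$ be a real-valued Hecke--Maass cusp form on $\mathbb X=\mathrm{SL}_2(\Z)\backslash\mathbb H$, with Laplace eigenvalue $\frac14+t^2$ and Hecke eigenvalues $\lambda(n)$. Up to a constant factor,
\begin{equation}\label{eq:fourier}
\varphi(x+iy)=\sqrt y\sum_{n\ge1}\lambda(n)K_{it}(2\pi ny)\cs(2\pi nx),
\end{equation}
where $\cs=\cos$ if $\varphi$ is even under the reflection $\iota(x+iy)=-x+iy$, and $\cs=\sin$ if it is odd.

We want to count the \emph{nodal domains} of $\varphi$, that is, the connected components of $\{\varphi\ne0\}$ in $\mathbb X$. Following \cite{GhRS}, a nodal domain is \emph{inert} if $\iota$ maps it to itself, and \emph{split} otherwise. Write $\Nin(\varphi)$ and $\Nsp(\varphi)$ for the two counts. Odd forms have no inert domains. For even forms the following is known.

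\begin{theorem}[Ghosh--Reznikov--Sarnak \cite{GhRS}]\label{thm:old}
Every even Hecke--Maass cusp form on $\mathbb X$ satisfies $t\lesssim\Nin(\varphi)\lesssim t\log t$.
\end{theorem}

This leaves the order of $\Nin$ open. It also leaves open whether a positive proportion of the nodal domains are split, although the conjecture of Bogomolny and Schmit \cite{BS} predicts $\Theta(t^2)$ domains in total. To our knowledge, no lower bound of larger order than $t$ has been proved for the total, even under the Lindel\"of hypothesis or for almost all forms. We settle both questions.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that the following holds for every Hecke--Maass cusp form $\varphi$ on $\mathbb X$ with $t$ sufficiently large.
\begin{enumerate}
\item If $\varphi$ is even, then $\Nin(\varphi)\ge c\,t\log t$. Consequently $\Nin(\varphi)=\Theta(t\log t)$.
\item For either parity, $\Nsp(\varphi)\ge t^{1+c}$. Consequently all but a proportion $O(t^{-c}\log t)$ of the nodal domains of $\varphi$ are split.
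\end{enumerate}
\end{theorem}

The upper bound in Theorem \ref{thm:old} is needed only for the two stated consequences.

\begin{remark}
The two orders of growth have a simple explanation. At height $y$, the terms of \eqref{eq:fourier} with $n<N:=t/(2\pi y)$ oscillate, and the later ones decay exponentially.
\begin{itemize}
\item For $y\asymp t$ there are boundedly many oscillating terms. This region has length $\Theta(1)$ and yields $\Theta(t)$ sign changes. It is the source of the lower bound in Theorem \ref{thm:old}.
\item For $N$ large but at most a small power of $t$, we show that $\varphi$ is approximately Gaussian at the scale of the wavelength $1/t$. This belt has length $\Theta(\log t)$, and its area is a power of $t$ larger than $1/t$. Order $t$ sign changes per unit length give Point 1, and order $t^2$ domains per unit area give Point 2.
\item Further down there are too many terms for our approximation, and we discard that region.
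\end{itemize}
\end{remark}

\subsection{Motivation}

Berry's conjecture \cite{Berry} says that eigenfunctions of a chaotic system look locally like Gaussian random waves. Hejhal and Rackner \cite{HR} tested this numerically on $\mathbb X$, argued heuristically for a central limit theorem for \eqref{eq:fourier}, and raised the problem of understanding the nodal sets. For random waves, Nazarov and Sodin \cite{NS09,NS16} proved that the number of nodal domains is proportional to the eigenvalue times the area.

For Maass forms, the known lower bounds come from sign changes along the fixed curve of $\iota$. On suitable \emph{compact} segments of that curve, the number of sign changes is at least $t^{1/12-\varepsilon}$ under the Lindel\"of hypothesis \cite{GhRS}, and at least $t^{1/8-\varepsilon}$ for almost all even forms \cite{Jung}. It tends to infinity unconditionally \cite{JJ}. Conditional bounds $t^{1-\varepsilon}$ appear in \cite{Ki,KKL}. We do not improve these local results. They produce only inert domains, however, so by Theorem \ref{thm:old} this approach cannot give more than $t\log t$ domains. Point 2 passes that barrier.

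Our strategy is taken from the work of Geshkovski, Rigollet and Sun \cite{GeRS} on the modes of Gaussian kernel density estimators. They isolate a growing belt in the tail of the sample, justify a Gaussian approximation there by tracking the size of the cumulants, and integrate the Kac--Rice density over the belt. The length of the belt produces a logarithmic factor that no fixed window detects. Here the cusp plays the role of the tail.

Since $\varphi$ is deterministic, our randomness must come from the base point. This device is due to Bourgain \cite{Bou} for toral eigenfunctions; see also \cite{BW}. Ingremeau and Rivera \cite{IR} obtain Gaussian limits from WKB sums by letting the phases equidistribute on a mesoscopic scale, as we do. What is new here is an approximation for every Hecke--Maass form that reaches a power of $t$ many terms, and a proof that the resulting Gaussian field is nondegenerate.

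\subsection{Sketch of the proof}

Theorem \ref{thm:main} follows from two more precise statements.

\begin{proposition}\label{prop:signs}
If $\varphi$ is even and $t$ is large, then $y\mapsto\varphi(iy)$ has $\gtrsim t\log t$ sign changes in $[t^{0.99},t]$.
\end{proposition}

\begin{proposition}\label{prop:domains}
There is an absolute $c_0>0$ such that, for $t$ large, there exists $M\in[t^{c_0},t^{0.01}]$ for which $\varphi$ has $\gtrsim tM$ split nodal domains contained in the strip $t/(20M)\le y\le t/M$.
\end{proposition}

The strip has area $\asymp M/t$, so the count in Proposition \ref{prop:domains} has the order predicted in \cite{BS}.

On a vertical block of length $t^{-2/3}$, the series \eqref{eq:fourier} is close to a trigonometric sum with fixed frequencies $\sqrt{1-n^2/N^2}$. In Section \ref{sec:model} we write down the Gaussian field with the same covariance, and count its sign changes by the Kac--Rice formula. In Section \ref{sec:approx} we justify the approximation. For most $N$ the frequencies satisfy no short approximate integer relation, so the terms behave like independent random variables. The higher cumulants are then controlled by a third-moment ratio, as the first Edgeworth correction is in \cite{GeRS}. Lower bounds only require weak convergence, so we do not need to approximate densities.

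One difficulty remains. When $N$ is a small power of $t$, no asymptotic formula for $\sum_{n\le N}\lambda(n)^2$ is known. The spectral measure of the Gaussian field is therefore unknown, and it might be too degenerate to allow closed nodal domains. In Section \ref{sec:proof} we use the Hecke relations to select scales at which this does not happen.

\subsection{Notation}

We write $f\lesssim g$ or $f=O(g)$ if $|f|\le Cg$, and $f\asymp g$ or $f=\Theta(g)$ if both $f\lesssim g$ and $g\lesssim f$. Constants never depend on $\varphi$, and $t$ is always large. Lebesgue measure is denoted by $|\cdot|$. The space $C(\R^d)$ carries the topology of locally uniform convergence.

We use two arithmetic facts: the Hecke relations
\[
\lambda(m)\lambda(n)=\sum_{d\mid(m,n)}\lambda(mn/d^2),\qquad\lambda(1)=1,
\]
and the Kim--Sarnak bound \cite{KS}, which states that $|\lambda(n)|\le\tau(n)n^{7/64}$ with $\tau$ the divisor function. Put $S(N)=\sum_{n\le N}\lambda(n)^2$. For a prime $p$ we have $\lambda(p^2)=\lambda(p)^2-1$, so $\lambda(p)^2+\lambda(p^2)^2\ge\frac34$. Summing over $p\le\sqrt N$ gives the lower bound in
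\begin{equation}\label{eq:hecke}
|\lambda(n)|\lesssim n^{1/8},\qquad N^{2/5}\lesssim S(N)\lesssim N^{5/4}\quad(N\ge1).
\end{equation}

\section{Kac--Rice for the Gaussian model}\label{sec:model}

\subsection{The Kac--Rice formula}

For $h\in C(\R)$, let $Z(h)$ be the supremum of all $m\ge0$ for which there are points $0\le\beta_0<\dots<\beta_m\le1$ with $h(\beta_{i-1})h(\beta_i)<0$ for $1\le i\le m$. The functional $Z$ is lower semicontinuous. If $h$ is real analytic and not identically zero, then $Z(h)$ is the number of its zeros of odd order in $(0,1)$.

\begin{theorem}[Kac--Rice; see {\cite[Chapters 1 and 3]{AW}}]\label{thm:KR}
Let $g$ be a centered stationary Gaussian process on $\R$ with smooth paths and unit variance. Almost surely its zeros are simple, and
\[
\E Z(g)=\frac1\pi\big(\E g'(0)^2\big)^{1/2}.
\]
\end{theorem}

\subsection{Computing the Gaussian model}

We parametrize the height by $y=\frac t{2\pi}e^{-u}$, so that $u$ is hyperbolic arclength on vertical lines. Set
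\[
\kappa(v)=\Big(\frac t{2\pi}\Big)^{1/2}e^{\pi t/2}K_{it}(tv),\qquad
\Phi(x,u)=\sum_{n\ge1}\lambda(n)\kappa(ne^{-u})\cs(2\pi nx).
\]
Then $\Phi(x,u)$ is a positive multiple of $\varphi(x+iy)$. For $N=e^u>1$ and $1\le n<N$, define
\[
v_n=\frac nN,\qquad w_n=\sqrt{1-v_n^2},\qquad a_n=\lambda(n)w_n^{-1/2}.
\]
The relevant variance, spectral measure and third-moment ratio are
\begin{equation}\label{eq:data}
V=\sum_{n<N}a_n^2\ge1,\qquad
\mu_u=\frac1V\sum_{n<N}a_n^2\,\delta_{v_n},\qquad
\eta=V^{-3/2}\sum_{n<N}|a_n|^3.
\end{equation}
The next lemma is proved in Section \ref{sec:pf-freeze}.

\begin{lemma}\label{lem:freeze}
Suppose that $2\le N=e^u\le t^{1/100}$ and $\operatorname{dist}(N,\Z)\ge t^{-1/20}$. There are real numbers $\theta_n$ such that, uniformly for $x\in\R$ and $|s|\le2t^{1/3}$,
\[
\Phi\Big(x,u+\frac st\Big)=\sum_{n<N}a_n\cos(\theta_n+w_ns)\cs(2\pi nx)+O(t^{-1/5}).
\]
\end{lemma}

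Let $x$ and $s$ be independent and uniform on $[0,1]$ and $[0,t^{1/3}]$ respectively. Zooming in at this random base point gives the random functions
\begin{equation}\label{eq:local}
F_u(\alpha,\beta)=\frac2{\sqrt V}\,\Phi\Big(x+\frac{\alpha}{2\pi N},\,u+\frac{s+\beta}t\Big),\qquad
f_u(\beta)=\sqrt{\frac2V}\,\Phi\Big(0,\,u+\frac{s+\beta}t\Big).
\end{equation}
We use $f_u$ only for even $\varphi$.

For a probability measure $\mu$ on $[0,1]$, let $G_\mu$ be the centered stationary Gaussian field on $\R^2$ with covariance
\begin{equation}\label{eq:cov}
\E\, G_\mu(\alpha,\beta)G_\mu(0,0)=\int\cos(v\alpha)\cos\big(\sqrt{1-v^2}\,\beta\big)\dd\mu(v),
\end{equation}
and put $g_\mu(\beta)=G_\mu(0,\beta)$. The spectral measure of $G_\mu$ is obtained by dividing the mass at $v$ equally among the points $(\pm v,\pm\sqrt{1-v^2})$. It has compact support, so the paths are smooth. When $\mu$ has density $\frac2\pi(1-v^2)^{-1/2}$, the field $G_\mu$ is Berry's isotropic random wave.

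\subsection{Sign changes and closed domains of the model}

Theorem \ref{thm:KR} and \eqref{eq:cov} give
\begin{equation}\label{eq:rho}
\E Z(g_\mu)=\rho(\mu):=\frac1\pi\Big(\int(1-v^2)\dd\mu(v)\Big)^{1/2}.
\end{equation}
The function $\rho$ is continuous under weak convergence.

To detect nodal domains we use a barrier event, as in \cite{NS09}. Let $\mathcal E$ be the set of $h\in C(\R^2)$ such that $h(0)>0$ and $h<0$ on the boundary of some open set $U$ with $0\in U\subset B(0,60)$. The set $\mathcal E$ is open. For $h\in\mathcal E$, the nodal domain containing $0$ lies in $B(0,60)$.

\begin{lemma}\label{lem:barrier}
If the support of $\mu$ meets both $[0,\frac1{32}]$ and $[\frac1{16},\frac12]$, then $\PP(G_\mu\in\mathcal E)>0$.
\end{lemma}

\begin{proof}
We perturb a checkerboard pattern; compare \cite{KW}. Write
\[
h_v(\alpha,\beta)=\cos(v\alpha)\cos\big(\sqrt{1-v^2}\,\beta\big).
\]
The support of a centered Gaussian law is the closure of its Cameron--Martin space \cite[Theorem 3.6.1]{Bog}. For $G_\mu$, this space contains $\int h_v\,\omega(v)\dd\mu(v)$ for every real $\omega\in L^2(\mu)$. Letting $\omega\dd\mu$ approximate a point mass, we see that the support contains the linear span of $\{h_v:v\in\operatorname{supp}\mu\}$. Since $\mathcal E$ is open, it suffices to find an element of $\mathcal E$ in this span.

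Choose $v\in[\frac1{16},\frac12]$ and $v'\in[0,\frac1{32}]$ in $\operatorname{supp}\mu$. In the coordinates $A=v\alpha$ and $B=\sqrt{1-v^2}\,\beta$,
\[
h_v=\cos A\cos B,\qquad h_{v'}=\cos(pA)\cos(qB),\qquad 0\le p<1<q\le2/\sqrt3.
\]
Let $U=\{|A|+|B|<\pi\}$. It lies in $B(0,60)$, because $16\pi<60$. On $\partial U$ we have $h_v=-\cos^2A$, which is negative except at the four points $(\pm\frac\pi2,\pm\frac\pi2)$. At those points $h_{v'}=\cos(\frac{p\pi}2)\cos(\frac{q\pi}2)<0$. By compactness, $h_v+\varepsilon h_{v'}<0$ on $\partial U$ for small $\varepsilon>0$. This function is positive at the origin, so it belongs to $\mathcal E$.
\end{proof}

\section{Justifying the Gaussian approximation}\label{sec:approx}

\subsection{Convergence at good heights}

Let $r\ge2$ be an integer. We say that $u=\log N$ is \emph{$r$-good} for $\varphi$ if the following conditions hold.
\begin{enumerate}
\item[(G1)] $2\le N\le t^{1/(100r)}$ and $\operatorname{dist}(N,\Z)\ge t^{-1/20}$.
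\item[(G2)] $\big|\sum_{n<N}m_nw_n\big|\ge t^{-1/10}$ for all integers $m_n$ with $0<\sum_n|m_n|\le r$.
\item[(G3)] $\eta\le1/r$.
\end{enumerate}

\begin{proposition}\label{prop:clt}
Let $\varphi_k$ be Hecke--Maass cusp forms, and let $u_k$ be $r_k$-good for $\varphi_k$, where $r_k\to\infty$. Suppose that $\mu_{u_k}\to\mu$ weakly. Then $F_{u_k}$ converges in law to $G_\mu$ in $C(\R^2)$. If the forms are even, then $f_{u_k}$ converges in law to $g_\mu$ in $C(\R)$.
\end{proposition}

\begin{proof}
We drop the index $k$. Condition (G1) forces $t\to\infty$. By Lemma \ref{lem:freeze} and $V\ge1$, we may replace $F_u$ by
\[
P(\alpha,\beta)=\frac2{\sqrt V}\sum_{n<N}a_n\cos\big(\theta_n+w_n(s+\beta)\big)\cs(2\pi nx+v_n\alpha).
\]

\emph{Step 1: moments in $s$.} Let $b_n$ be complex numbers with $|b_n|\le C|a_n|/\sqrt V$, where $C$ is fixed. Put
\[
Y=\operatorname{Re}\sum_{n<N}b_ne^{iw_ns},\qquad
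\widetilde Y=\operatorname{Re}\sum_{n<N}b_ne^{i\omega_n},\qquad
W=\frac12\sum_{n<N}|b_n|^2,
\]
where the $\omega_n$ are independent and uniform on $[0,2\pi]$.

Fix an integer $q\ge1$, so that $q\le r$ eventually. Expanding $Y^q$ produces exponentials $\exp(is\sum_nm_nw_n)$ with $\sum_n|m_n|\le q$. The terms with $m=0$ sum to $\E\widetilde Y^q$. By (G2), each remaining exponential has mean at most $2t^{-1/3+1/10}$ in absolute value. The Cauchy--Schwarz inequality gives $\sum_n|b_n|\le C\sqrt N$. Hence, by (G1),
\[
\E_sY^q-\E\widetilde Y^q=O_{q,C}\big(N^{q/2}t^{-7/30}\big)=O_{q,C}(t^{-1/5}).
\]
The variable $\widetilde Y$ is a sum of independent centered terms, and its variance is $W\le C^2$. Its cumulant of order $p\ge3$ is $O_p(\sum_n|b_n|^p)=O_{p,C}(\eta)$. Let $\gamma_q$ be the $q$-th moment of a standard Gaussian. Expressing moments through cumulants, we obtain
\begin{equation}\label{eq:moments}
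\E_sY^q=\gamma_qW^{q/2}+O_{q,C}\big(\eta+t^{-1/5}\big).
\end{equation}

\emph{Step 2: finite-dimensional distributions.} Fix finitely many points $(\alpha_j,\beta_j)$ and real numbers $c_j$. For each $x$, the sum $\sum_jc_jP(\alpha_j,\beta_j)$ has the form $Y$, with
\[
b_n=\frac{2a_n}{\sqrt V}\,e^{i\theta_n}\sum_jc_je^{iw_n\beta_j}\cs(2\pi nx+v_n\alpha_j).
\]
The product formulas for $\cs$ give
\[
W(x)=\overline W+\operatorname{Re}\sum_{n<N}d_ne^{4\pi inx},
\]
where $d_n=O(a_n^2/V)$ and
\[
\overline W=\sum_{j,l}c_jc_l\int\cos\big(v(\alpha_j-\alpha_l)\big)\cos\big(\sqrt{1-v^2}\,(\beta_j-\beta_l)\big)\dd\mu_u(v).
\]
By orthogonality and (G3),
\[
\E_x\big(W-\overline W\big)^2\lesssim V^{-2}\sum_{n<N}a_n^4\le\eta\to0.
\]
Moreover $W$ is bounded, and $\overline W$ converges to the variance of $\sum_jc_jG_\mu(\alpha_j,\beta_j)$. Averaging \eqref{eq:moments} over $x$ shows that every moment converges to the corresponding Gaussian moment. The method of moments and the Cram\'er--Wold device give convergence of the finite-dimensional distributions.

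\emph{Step 3: tightness.} Since $v_n,w_n\le1$, each derivative of $P$ at a fixed point has the form $Y$ with $C=2$. Thus \eqref{eq:moments} with $q=2$ shows that $\E\|P\|_{H^2(B)}^2$ is bounded for every fixed disc $B$. The embedding $H^2(B)\subset C(\overline B)$ is compact, which proves tightness.

For $f_u$ we repeat the argument with $b_n=\sqrt{2/V}\,a_ne^{i\theta_n}\sum_jc_je^{iw_n\beta_j}$. Now $W$ is deterministic, and it converges to the variance of $\sum_jc_jg_\mu(\beta_j)$.
\end{proof}

Compactness turns this limit theorem into estimates at a fixed value of $r$. This is what allows $N$ to be a fixed power of $t$.

\begin{corollary}\label{cor:uniform}
Let $\varepsilon>0$. There is $r=r(\varepsilon)$ such that the following holds for every $\varphi$ and every $r$-good $u$.
\begin{enumerate}
\item If $\varphi$ is even, then $\E Z(f_u)\ge\rho(\mu_u)-\varepsilon$.
\item If $\mu_u([0,\frac1{32}])\ge\varepsilon$ and $\mu_u([\frac1{16},\frac12])\ge\varepsilon$, then $\PP(F_u\in\mathcal E)\ge1/r$.
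\end{enumerate}
\end{corollary}

\begin{proof}
Otherwise there is a counterexample for every $r$. Along a subsequence the same statement fails, and $\mu_u$ converges weakly to some $\mu$. Proposition \ref{prop:clt} then applies.

In the first case, lower semicontinuity of $Z$ and \eqref{eq:rho} give
\[
\liminf\E Z(f_u)\ge\rho(\mu)=\lim\rho(\mu_u),
\]
a contradiction. In the second case, $\mu$ gives mass at least $\varepsilon$ to each of the two closed intervals. Since $\mathcal E$ is open, Lemma \ref{lem:barrier} gives
\[
\liminf\PP(F_u\in\mathcal E)\ge\PP(G_\mu\in\mathcal E)>0.
\]
This contradicts $\PP(F_u\in\mathcal E)<1/r\to0$.
\end{proof}

\subsection{Finding good heights}

Write $I_M=[\log M,\log2M]$, and set
\[
\delta_r=\frac{2^{-r}}{200(r+1)}.
\]
The next lemma is proved in Section \ref{sec:pf-dioph}.

\begin{lemma}\label{lem:dioph}
If $2\le M\le t^{\delta_r}$ and $t$ is large in terms of $r$, then the set of $u\in I_M$ violating \textup{(G2)} has measure $O_r(t^{-\delta_r})$.
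\end{lemma}

\begin{lemma}\label{lem:good}
For all $r\ge2$ and $A\ge1$ there is $M_0=M_0(r,A)$ with the following property. Suppose that
\[
M_0\le M\le t^{\delta_r}\qquad\text{and}\qquad S(2M)\le A\,S(M/2).
\]
Then there is a measurable set $\mathcal G_M\subset I_M$ with $|\mathcal G_M|\ge\frac13$ such that every $u\in\mathcal G_M$ is $r$-good and satisfies $V\le20\,S(2M)$.
\end{lemma}

\begin{proof}
Taking $M_0$ large makes $t$ large as well. On $I_M$ we have $N\le M^2\le t^{1/(100r)}$. The condition $\operatorname{dist}(N,\Z)\ge t^{-1/20}$ fails on a set of measure $O(t^{-1/20})$. With Lemma \ref{lem:dioph}, this shows that (G1) and (G2) hold outside a set of measure $0.1$.

The function $z\mapsto(1-e^{-2z})^{-1}$ is decreasing on $(0,\infty)$. Integrating term by term and using \eqref{eq:hecke}, we get
\begin{align*}
\int_{I_M}V\dd u&\le S(2M)\int_0^{\log2}\frac{\dd z}{(1-e^{-2z})^{1/2}}\le2S(2M),\\
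\int_{I_M}\sum_{n<N}|a_n|^3\dd u&\lesssim M^{1/8}S(2M)\int_0^{\log2}\frac{\dd z}{(1-e^{-2z})^{3/4}}\lesssim M^{1/8}S(2M).
\end{align*}
By Markov's inequality, outside a further set of measure $0.2$ we have both $V\le20S(2M)$ and $\sum_n|a_n|^3\lesssim M^{1/8}S(2M)$. Since $V\ge S(M/2)\gtrsim M^{2/5}$, it follows that
\[
\eta\lesssim A\,M^{1/8}S(M/2)^{-1/2}\lesssim A\,M^{-3/40}.
\]
This gives (G3) when $M_0$ is large. Finally, $\log2-0.3>\frac13$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Proof of Proposition \ref{prop:signs}}

Set
\[
A=e^4,\qquad\rho_0=\frac1\pi\Big(\frac{\sqrt3}{40A}\Big)^{1/2}.
\]
Take $r=r(\rho_0/2)$ from Corollary \ref{cor:uniform}, and let $J=\lfloor\delta_r\log_2t\rfloor$. By telescoping and \eqref{eq:hecke}, for large $t$,
\[
\sum_{j=1}^J\log\frac{S(2^{j+1})}{S(2^{j-1})}\le2\log S(2^{J+1})\le2J.
\]
The summands are nonnegative, so at least half of them are at most $4$. Lemma \ref{lem:good} therefore applies to at least $J/2-O(1)$ of the scales $M=2^j$ with $1\le j\le J$. Let $\mathcal G$ be the union of the corresponding sets $\mathcal G_M$. Then $|\mathcal G|\gtrsim\log t$.

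For $u\in\mathcal G_M$, keeping only the terms with $n\le M/2$ gives
\[
\int(1-v^2)\dd\mu_u=\frac1V\sum_{n<N}\lambda(n)^2w_n\ge\frac{\sqrt3}2\cdot\frac{S(M/2)}{20\,S(2M)}\ge\frac{\sqrt3}{40A}.
\]
Hence $\rho(\mu_u)\ge\rho_0$, and Corollary \ref{cor:uniform} gives $\E Z(f_u)\ge\rho_0/2$ on $\mathcal G$.

Let $z(u')$ be the number of sign changes of the real analytic function $\Phi(0,\cdot)$ in $(u',u'+1/t)$. By \eqref{eq:local}, $\E Z(f_u)$ is the average of $z$ over $[u,u+t^{-2/3}]$. Let $\mathcal Z$ be the number of sign changes of $\Phi(0,\cdot)$ in $\mathcal G+[0,2t^{-2/3}]$. Each sign change is counted by $z(u')$ for a set of $u'$ of measure $1/t$. Fubini's theorem thus yields
\[
\mathcal Z\ge t\int_{\mathcal G}\E Z(f_u)\dd u\ge\frac{\rho_0}2\,t\,|\mathcal G|\gtrsim t\log t.
\]
Since $\delta_r<1/400$, these sign changes occur at heights $y\in[t^{0.99},t]$. \qed

\subsection{Proof of Proposition \ref{prop:domains}}

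Here we need a scale at which the mass of $\lambda(n)^2$ is spread over two separated ranges. The next lemma is proved in Section \ref{sec:pf-scale}.

\begin{lemma}\label{lem:scale}
There is an absolute constant $A\ge1$ such that, for every sufficiently large integer $J$ and every $\varphi$, there is $M\in[2^{J/10},2^{3J}]$ with
\[
\sum_{n\le M/32}\lambda(n)^2\ge\frac{S(2M)}A,\qquad
\sum_{M/8<n\le M/2}\lambda(n)^2\ge\frac{S(2M)}A.
\]
\end{lemma}

With this $A$, take $r=r(1/(20A))$ from Corollary \ref{cor:uniform}. Apply Lemma \ref{lem:scale} with $J=\lfloor\frac13\delta_r\log_2t\rfloor$. For large $t$ we obtain $t^{\delta_r/40}\le M\le t^{\delta_r}$ and $S(2M)\le A\,S(M/2)$, so Lemma \ref{lem:good} applies.

Let $u\in\mathcal G_M$. Then $M\le N\le2M$ and $V\le20S(2M)$, and also $a_n^2\ge\lambda(n)^2$. Therefore $\mu_u$ gives mass at least $1/(20A)$ to each of $[0,\frac1{32}]$ and $[\frac1{16},\frac12]$. Corollary \ref{cor:uniform} gives $\PP(F_u\in\mathcal E)\ge1/r$.

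The probability that $\operatorname{dist}(x,\frac12\Z)\le60/(2\pi N)$ is $O(1/M)$. Hence, with probability at least $1/(2r)$, we have $F_u\in\mathcal E$ and $\operatorname{dist}(x,\frac12\Z)>60/(2\pi N)$.

Consider this event. The region $y>1$ of $\mathbb X$ is the cylinder $(\R/\Z)\times(1,\infty)$. The base point $(x,u+s/t)$ lies in a nodal domain that is contained in the image of $B(0,60)$ under the change of variables in \eqref{eq:local}. This domain has the following properties:
\begin{itemize}
\item it lies in the strip $t/(20M)\le y\le t/M$;
\item it avoids the lines $x\in\frac12\Z$, so it is split;
\item its area with respect to $\mathrm dx\dd u$ is at most $\pi\,60^2/(2\pi Nt)\le1800/(Mt)$.
\end{itemize}
Let $\Omega$ be the union of all nodal domains with these three properties. Integrating over $u\in\mathcal G_M$ and using Fubini's theorem, we find that $\Omega$ has area at least $|\mathcal G_M|/(2r)\ge1/(6r)$. So $\Omega$ consists of at least $Mt/(10800\,r)$ nodal domains. The number $r$ is absolute, and the proposition follows with $c_0=\delta_r/40$. \qed

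\subsection{From sign changes to inert domains}

Proposition \ref{prop:domains} gives Point 2 of Theorem \ref{thm:main} for any $c<c_0$. For Point 1 we use a planarity argument, as in \cite{GhRS}.

An even form descends to the quotient
\[
\mathbb X/\iota\simeq D=\{z\in\mathbb H:0\le\operatorname{Re}z\le\tfrac12,\ |z|\ge1\},
\]
which is homeomorphic to a closed disc with one boundary point removed. By Proposition \ref{prop:signs}, there are $1<y_0<\dots<y_m$ with $m\gtrsim t\log t$ such that the values $\varphi(iy_j)$ alternate in sign. Label each boundary point $iy_j$ by the component of $D\cap\{\varphi\ne0\}$ that contains it.

Consecutive labels differ. No subsequence has the form $a,b,a,b$ with $a\ne b$, because two paths in a disc joining interlaced boundary points must meet. A sequence on $k$ labels with these two properties has length at most $2k-1$ \cite{DS}. Hence there are at least $m/2$ labels.

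Each nodal domain of $\mathbb X$ projects into a single component of $D\cap\{\varphi\ne0\}$. Points with different labels therefore lie in different nodal domains. These domains contain fixed points of $\iota$, so they are inert. This proves $\Nin(\varphi)\gtrsim t\log t$. The two consequences in Theorem \ref{thm:main} follow from the upper bound in Theorem \ref{thm:old}. \qed

\section{Additional proofs}

\subsection{Proof of Lemma \ref{lem:freeze}}\label{sec:pf-freeze}

We use the classical uniform asymptotics of $K_{it}$; see \cite{Bal,Dun}. Put $\Psi(v)=\operatorname{arccosh}(1/v)-\sqrt{1-v^2}$. For $0<v\le1-t^{-1/10}$,
\begin{equation}\label{eq:osc}
\kappa(v)=(1-v^2)^{-1/4}\Big[\cos\Big(t\Psi(v)-\frac\pi4\Big)+O\big(t^{-1}(1-v)^{-3/2}\big)\Big].
\end{equation}
For $v\ge1+t^{-1/10}$,
\begin{equation}\label{eq:decay}
|\kappa(v)|\lesssim(v^2-1)^{-1/4}\exp\Big(-t\big[\sqrt{v^2-1}-\arccos(1/v)\big]\Big).
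\end{equation}
The error in \eqref{eq:osc} contributes $O(t^{-1/2})$. The bracket in \eqref{eq:decay} vanishes at $v=1$ and has derivative $\sqrt{v^2-1}/v$, so it is $\gtrsim t^{-3/20}v$ in the stated range. Thus $|\kappa(v)|\lesssim\exp(-t^{1/2}v)$ there.

The hypotheses give $|n/N-1|\ge t^{-3/50}$ for every $n$. For $|s|\le2t^{1/3}$, the argument $v=(n/N)e^{-s/t}$ therefore lies in the range of \eqref{eq:osc} when $n<N$, and in the range of \eqref{eq:decay} when $n>N$. By \eqref{eq:hecke}, the terms with $n>N$ contribute
\[
\lesssim\sum_{n\ge1}n^{1/8}\exp\big(-t^{1/2}n/(2N)\big)\lesssim t^{-1}.
\]

Now let $n<N$. Since $\Psi'(v)=-\sqrt{1-v^2}/v$,
\[
\frac{\mathrm d}{\mathrm ds}\,t\Psi(v)=\sqrt{1-v^2},\qquad
\frac{\mathrm d^2}{\mathrm ds^2}\,t\Psi(v)=\frac{v^2}{t\sqrt{1-v^2}}\le t^{-19/20}.
\]
With $\theta_n=t\Psi(v_n)-\pi/4$, the phase in \eqref{eq:osc} is thus $\theta_n+w_ns+O(t^{-17/60})$. The amplitude $(1-v^2)^{-1/4}$ is at most $t^{1/40}$, and it differs from $w_n^{-1/2}$ by $O(t^{1/8-2/3})$. Consequently
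\[
\kappa(v)=w_n^{-1/2}\cos(\theta_n+w_ns)+O(t^{-1/4}).
\]
Summing over $n<N$ and using $\sum_{n<N}|\lambda(n)|\lesssim N^{9/8}\le t^{1/20}$ completes the proof. \qed

\subsection{Proof of Lemma \ref{lem:dioph}}\label{sec:pf-dioph}

We multiply over conjugates, a standard way to bound sums of square roots from below; see for instance \cite{HuR}. Fix a nonzero integer vector $(m_n)_{n<2M}$ with $\sum_n|m_n|\le r$. Let $B$ be its support and let $n_*=\max B$. For $X>n_*^2$, define
\[
Q(X)=\prod_{\epsilon\in\{\pm1\}^B}\ \sum_{n\in B}\epsilon_nm_n\sqrt{X-n^2}.
\]
The product is even in each square root. Hence $Q$ is a polynomial with integer coefficients, of degree at most $2^r$. Each factor is real analytic on $(n_*^2,\infty)$. None vanishes identically, since its derivative is unbounded as $X\downarrow n_*^2$. Therefore $Q\ne0$.

Suppose that $N\in[M,2M]$, that $N>n_*$, and that $|\sum_nm_nw_n|<t^{-1/10}$. At $X=N^2$, one factor of $Q$ is at most $2Mt^{-1/10}$ in absolute value, and every factor is at most $2rM$. So
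\[
|Q(N^2)|\le b:=t^{-1/10}(2rM)^{2^r},
\]
and $b<1$ for large $t$. The leading coefficient of $Q$ is a nonzero integer. It follows that $Q$ is nonconstant, and that $N^2$ lies within $b^{2^{-r}}$ of one of its at most $2^r$ complex roots.

The set of such $N^2$ has measure $O_r(Mt^{-2^{-r}/10})$, and the same bound holds for the corresponding set of $u=\log N$. There are at most $(4M+1)^r$ vectors $m$. The exceptional set therefore has measure
\[
O_r\big(M^{r+1}t^{-2^{-r}/10}\big)=O_r(t^{-\delta_r}).\tag*{\qed}
\]

\subsection{Proof of Lemma \ref{lem:scale}}\label{sec:pf-scale}

For $j\ge0$, put
\[
D_j=\sum_{2^{j-1}<n\le2^j}\lambda(n)^2,\qquad
h(j)=\begin{cases}j/4,&j\le J,\\ J/4+2(j-J),&j\ge J.\end{cases}
\]
By \eqref{eq:hecke} we have $D_j\lesssim2^{5j/4}$. So $D_j2^{-h(j)}$ attains its maximum $H$ at some index, which we call $j$ from now on.

We first locate $j$. From
\[
2^{2J/5}\lesssim S(2^J)\le H\sum_{i\le J}2^{i/4}
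\]
we get $H\gtrsim2^{3J/20}$. If $j\le J$, then $H\lesssim2^j$, so $j\ge3J/20-O(1)$. If $j>J$, then $H\lesssim2^{7J/4-3j/4}$, so $j\le32J/15+O(1)$. In both cases $M:=2^{j+5}$ lies in $[2^{J/10},2^{3J}]$ for large $J$.

The increments of $h$ lie between $\frac14$ and $2$. By maximality,
\[
D_i\le2^{-(j-i)/4}D_j\quad(i\le j),\qquad D_i\le4^{i-j}D_j\quad(i\ge j).
\]
Summing over $i\le j+6$ gives $S(2M)\lesssim D_j$. Since $2^j=M/32$, this proves the first inequality.

For the second, the Hecke relations give $\lambda(n)=\lambda(2)\lambda(2n)-\lambda(4n)$ for every $n$, and $|\lambda(2)|\le3$. Applying this identity to $n$, $2n$ and $4n$ yields
\[
\lambda(n)^2\lesssim\lambda(8n)^2+\lambda(16n)^2.
\]
Summing over $2^{j-1}<n\le2^j$, we obtain
\[
S(2M)\lesssim D_j\lesssim D_{j+3}+D_{j+4}=\sum_{M/8<n\le M/2}\lambda(n)^2.\tag*{\qed}
\]

\section{Concluding remarks}

We have determined the order of the number of inert nodal domains of every even Hecke--Maass cusp form on the modular surface. We have also shown that split domains outnumber inert ones by a power of $t$. Along the way, Proposition \ref{prop:clt} establishes a local Gaussian limit for every form at good heights $y=t^{1-o(1)}$, with a spectral measure determined by the Hecke eigenvalues.

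The Bogomolny--Schmit conjecture remains open. Our exponent $c$ is small, and it is not explicit because Corollary \ref{cor:uniform} is proved by compactness. All the domains we construct meet the region $y\ge t^{0.99}$. It would be interesting to find split domains in a fixed compact part of $\mathbb X$, and to determine whether $\Nin(\varphi)/(t\log t)$ converges.

\end{document}
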